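\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}

\title{An Entropic Descent Approach to Lower Bounds for\\
Private Information Retrieval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a user privately retrieves one of $n$ bits from two servers, with queries of $t$ bits, answers of $\ell$ bits, and success probability $\frac{1+\gamma}{2}$. We prove that
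$$
t\geq\frac{\gamma^2n}{3\cdot2^\ell}-\ell-2.
$$
Goldreich, Karloff, Schulman, and Trevisan obtained a bound of this form for linear answers. For general answers the estimate of Wehner and de Wolf had $2^{2\ell}$ in place of $2^\ell$. We close this gap, also when the user inspects only part of each answer, and we close the corresponding gap for two-query locally decodable codes over large alphabets.

As a consequence, the lower bound for the communication $2(t+\ell)$ rises from $(5-o(1))\log n$, proved in 2005, to $(6-o(1))\log n$. If the four messages may have different lengths, their total is at least $(\frac{11}{2}-o(1))\log n$. We also improve Mann's bound for every fixed number of servers. The bound for unequal messages adapts the correction histories of Burstein, Iosevich, and Krause. In the main argument, a database is represented by a unit vector of small relative entropy, and this entropy pays for the updates of a predictor, whose cost is measured by a second moment at the representing vector.
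\end{abstract}

\section{Introduction}

A user who wants one bit of an $n$-bit database can request it by sending $\log n$ bits, but the server then learns which bit is wanted. Chor, Goldreich, Kushilevitz, and Sudan \cite{CGKS} showed that if two servers hold the database and do not communicate, the user can hide the index from each of them while exchanging only $O(n^{1/3})$ bits. How much communication does this privacy force?

The upper bound has fallen a long way. Dvir and Gopi \cite{DG} reached $n^{o(1)}$, and a recent preprint \cite{PSM} gives $2^{O((\log\log n)^2)}$. Lower bounds are harder to come by, since a server may apply an arbitrary function to the database and the user may combine the answers in an arbitrary way.

We use the following model. The database is $x\in\{-1,1\}^n$, and there are $q\geq2$ servers. To retrieve $x_i$, the user draws queries $u=(u_1,\ldots,u_q)$ from a distribution $\pi_i$ on $U_1\times\cdots\times U_q$, where $|U_k|\leq2^{t_k}$. Server $k$ returns $a_k(u_k,x)\in\{-1,1\}^{\ell_k}$, and the user outputs a sign. Let $g_i(u,a)\in[-1,1]$ be the expected output, conditioned on the queries $u$, when the answers are $a=(a_1,\ldots,a_q)$. The expected output on the database $x$ is
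\begin{equation}\label{eq:y}
y_i(x)=\sum_u\pi_i(u)\,g_i\bigl(u,a_1(u_1,x),\ldots,a_q(u_q,x)\bigr).
\end{equation}
The scheme is \emph{private} if, for every $k$, the distribution $\mu_k$ of $u_k$ does not depend on $i$. It has \emph{advantage} $\gamma\in(0,1]$ if
\begin{equation}\label{eq:advantage}
\frac1n\,\E\sum_{i=1}^nx_iy_i(x)\geq\gamma
\end{equation}
for uniformly random $x$. Thus we ask for success probability $\frac{1+\gamma}{2}$ only on average, and randomized servers are covered by fixing their coins.

We put $t=\max_kt_k$ and $\ell=\max_k\ell_k$. If, for each value of the user's coins, the output depends on at most $b$ bits of each answer, we set
\begin{equation}\label{eq:R}
R=\sum_{j=0}^b\binom{\ell}{j}\leq\min\{2^\ell,(\ell+1)^b\}.
\end{equation}
The choice $b=\ell$, $R=2^\ell$ is always allowed. We write $\log$ for the binary logarithm, $\ln$ for the natural one, and $[n]=\{1,\ldots,n\}$. Constants $c$ and $C$ are positive and depend only on their subscripts.

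For two servers whose answers are linear functions of the database, Goldreich, Karloff, Schulman, and Trevisan \cite{GKST} proved that $t=\Omega(n/2^\ell)$, and that $2^\ell$ may be replaced by $O(\ell^b)$. Kerenidis and de Wolf \cite{KdW} removed linearity at the price of a larger power of $2^\ell$. Wehner and de Wolf \cite{WdW} reduced that price and obtained a lower bound for $t$ of order
\begin{equation}\label{eq:old}
\frac{n}{2^bR},
\end{equation}
which is $n/2^{2\ell}$ for an unrestricted user. Our first result removes the factor $2^b$, so that general schemes obey the bound known for linear ones.

\begin{theorem}\label{thm:tradeoff}
Every private two-server scheme with advantage $\gamma$ satisfies
\begin{equation}\label{eq:tradeoff}
\gamma^2n\leq3R\,(t+\log R+2).
\end{equation}
\end{theorem}

In particular, for fixed $\gamma$, queries of length $n^{o(1)}$ force $\ell\geq(1-o(1))\log n$, twice the length given by \eqref{eq:old}.

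This affects the total communication, which is counted in \cite{WdW} as $2(t+\ell)$. Mann \cite{Mann} proved the lower bound $(\frac{q^2}{q-1}-o(1))\log n$ for $q$ servers. For two servers, its constant $4$ was raised to $4.4$ in \cite{KdW} and to $5$ in \cite{WdW}. We know of no later improvement.

\begin{theorem}\label{thm:communication}
Let $n\geq4$. Every private two-server scheme with advantage $\gamma$ satisfies
\begin{equation}\label{eq:six}
2(t+\ell)\geq6\log n-C_\gamma\log\log n
\end{equation}
and
\begin{equation}\label{eq:unequal}
t_1+t_2+\ell_1+\ell_2\geq\frac{11}{2}\log n-C_\gamma\log\log n.
\end{equation}
Every private $q$-server scheme with advantage $\gamma$ satisfies, with $r=\lceil q/2\rceil$,
\begin{equation}\label{eq:many}
q(t+\ell)\geq\left(q+\frac{q^2}{r(q-1)}\right)\log n-C_{q,\gamma}\log\log n.
\end{equation}
\end{theorem}

The constant in \eqref{eq:many} exceeds $\frac{q^2}{q-1}$ for every $q$. It is $\frac{21}{4}$ instead of $\frac92$ for three servers, and $\frac{20}{3}$ instead of $\frac{16}{3}$ for four. Theorem~\ref{thm:tradeoff} settles whether the bounds of \cite{GKST} need linearity. It does not settle the larger question of whether two servers need $\omega(\log n)$ communication.

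\subsection{Descent and the earlier lower bounds}

Burstein, Iosevich, and Krause \cite{BIK} study subsets of bounded orthonormal systems by the following method. They represent a target by a measure of small relative entropy and predict its coefficients by entropic mirror descent. The initial entropy pays for every correction, and the resulting predictions cannot correlate strongly with random signs. Our main argument has a similar shape: the coefficients are the numbers $y_i(x)$, and the random signs are the bits of the database. Condition \eqref{eq:advantage} asserts a strong correlation, so the entropy must be large.

Our representing vector is the superposition used in \cite{KdW,WdW}. Those papers extract one weakly biased bit from it, which amounts to normalizing a test matrix by its operator norm. That norm can be of order $R$, and it enters the estimate squared. The new observation is that the square of the test matrix has expectation only $O(R)$ at the representing vector, and that descent can be charged for this smaller quantity.

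The descent inequality itself is known. Updates with a quadratic correction are due to Cesa-Bianchi, Mansour, and Stoltz \cite{CMS}, with a matrix version by Steinhardt and Liang \cite{SL}. The form we need also follows from Tropp's matrix Laplace bounds \cite{Tropp}. Matrix inequalities were applied to binary two-query codes in \cite{BRW}, and the use of many copies of the vector for more than two queries goes back to \cite{KdW}.

For \eqref{eq:unequal} we use a feature of \cite{BIK}: the positions and signs of the corrections are a short description of the predictor. There the potential is Euclidean, and we combine the history of corrections with the sampling argument of Mann \cite{Mann} and Katz and Trevisan \cite{KT}.

\subsection{The plan of the proof}

Section~\ref{sec:smooth} replaces privacy by an upper bound on the probability of each query. Sections~\ref{sec:representation} and~\ref{sec:descent} contain the representation and the descent, which show that the answers must be long. Section~\ref{sec:sampling} reproves, in our model, the known fact that the queries must be long. Section~\ref{sec:histories} shows that a server with short answers must receive still longer queries. We combine these estimates in Section~\ref{sec:proofs} and apply them to codes in Section~\ref{sec:codes}. The only matrix inequality used without proof is the Golden--Thompson inequality, stated in Section~\ref{sec:descent}.

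\section{From privacy to smooth queries}\label{sec:smooth}

\begin{definition}
A scheme is \emph{$\Delta$-smooth of length $m$} if every $U_k$ is $[m]$, every answer has $\ell$ bits, and
$$
\pi_i\{u:u_k=v\}\leq\frac{\Delta}{m}
$$
for all $i\in[n]$, $k\in[q]$, and $v\in[m]$. Necessarily $\Delta\geq1$.
\end{definition}

\begin{lemma}\label{lem:smooth}
A private scheme gives a $2$-smooth scheme of length $m=2^{t+1}$ with the same $q$, $\ell$, $b$, and $\gamma$.
\end{lemma}

\begin{proof}
Replace each $v\in U_k$ by $\lceil2^t\mu_k(v)\rceil$ copies with the same answer, and let the user choose a copy uniformly. There are at most $2^{t+1}$ copies, and each has probability at most $2^{-t}$. Add unused queries and unused answer bits as needed.
\end{proof}

For $S\subset[q]$, write $u_S=(u_k)_{k\in S}$, and let $\pi_{i,S}$ be its distribution under $\pi_i$. If the scheme is $\Delta$-smooth and $S$ is nonempty, every atom of $\pi_{i,S}$ is at most $\Delta/m$. Hence
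\begin{equation}\label{eq:collision}
\sum_{u_S}\pi_{i,S}(u_S)^2\leq\frac{\Delta}{m}.
\end{equation}

\section{Representing a database by a unit vector}\label{sec:representation}

Fix a $\Delta$-smooth scheme of length $m$. We shall write $y_i(x)$ as a quadratic form whose matrix depends only on $i$, evaluated at a vector which depends only on $x$.

Let $\mathcal A$ be the family of subsets of $[\ell]$ with at most $b$ elements, so that $|\mathcal A|=R$. For $A\in\mathcal A$, let $\chi_A$ be the product of the coordinates in $A$. The function $g_i(u,\cdot)$ is an average of functions of at most $b$ bits of each answer, so it has a Fourier expansion
$$
g_i(u,a)=\sum_{A_1,\ldots,A_q\in\mathcal A}
\widehat g_i(u;A_1,\ldots,A_q)\prod_{k=1}^q\chi_{A_k}(a_k).
$$
In the Euclidean space $\mathcal H=\mathbb R^{[m]\times\mathcal A}$, we represent the answers of server $k$ by the unit vector
$$
e_k(v,A)=(mR)^{-1/2}\chi_A\bigl(a_k(v,x)\bigr).
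$$
Let $T_i\in\mathcal H^{\otimes q}$ be the tensor with entries
$$
T_i\bigl((u_1,A_1),\ldots,(u_q,A_q)\bigr)
=(mR)^{q/2}\pi_i(u)\,\widehat g_i(u;A_1,\ldots,A_q).
$$
It does not depend on $x$. For $S\subset[q]$, let $T_i^S\in\mathcal H^{\otimes S}$ be obtained by contracting the $k$th index of $T_i$ with $e_k$ for every $k\notin S$. By \eqref{eq:y}, $T_i^\emptyset=y_i(x)$.

\begin{lemma}\label{lem:contraction}
For every $x$, every $i$, and every nonempty $S\subset[q]$,
$$
\|T_i^S\|^2\leq\Delta R^{|S|}m^{|S|-1},
$$
where the norm is Euclidean.
\end{lemma}

\begin{proof}
For each $u$, substitute the true answers of the servers outside $S$ into $g_i(u,\cdot)$. What remains is a function of the other answers, bounded by one. By Parseval's identity its vector $f_u\in\mathbb R^{\mathcal A^S}$ of Fourier coefficients has norm at most one. The block of $T_i^S$ with a given value of $u_S$ is
$$
(mR)^{|S|/2}\sum_{u_{[q]\setminus S}}\pi_i(u)f_u,
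$$
and its norm is at most $(mR)^{|S|/2}\pi_{i,S}(u_S)$. We square, sum over $u_S$, and apply \eqref{eq:collision}.
\end{proof}

For two servers this is all we need.

\begin{lemma}\label{lem:two}
If $q=2$, there are real symmetric matrices $H_1,\ldots,H_n$ of order $2mR$ and unit vectors $\psi_x$ such that, for all $x$ and $i$,
$$
\langle\psi_x,H_i\psi_x\rangle=y_i(x)
\quad\text{and}\quad
\|H_i\psi_x\|^2\leq\Delta R.
$$
\end{lemma}

\begin{proof}
Regard $T_i$ as a matrix, and put
$$
\psi_x=\frac{1}{\sqrt2}\begin{pmatrix}e_1\\e_2\end{pmatrix},
\qquad
H_i=\begin{pmatrix}0&T_i\\T_i^{\mathsf T}&0\end{pmatrix}.
$$
Then $\langle\psi_x,H_i\psi_x\rangle=\langle e_1,T_ie_2\rangle=y_i(x)$. Moreover, $\|H_i\psi_x\|^2$ is the average of $\|T_i^{\{1\}}\|^2$ and $\|T_i^{\{2\}}\|^2$, and each is at most $\Delta R$.
\end{proof}

For more servers we reduce the second moment by averaging over many copies.

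\begin{lemma}\label{lem:many}
Let $r=\lceil q/2\rceil$ and $s=\lceil2Rm^{1-1/r}\rceil$. There are real symmetric matrices $H_1,\ldots,H_n$ of order $(2mR)^{rs}$ and unit vectors $\psi_x$ such that, for all $x$ and $i$,
$$
\langle\psi_x,H_i\psi_x\rangle=y_i(x)
\quad\text{and}\quad
\|H_i\psi_x\|^2\leq2^r\Delta.
$$
\end{lemma}

\begin{proof}
If $q$ is odd, add a server which receives an independent uniform query and whose answer is ignored. We may thus assume that $q=2r$. Let $\mathcal K=\mathcal H\oplus\mathcal H$, and put
$$
\xi_k=2^{-1/2}(e_k,e_{r+k})\in\mathcal K,
\qquad
\xi=\xi_1\otimes\cdots\otimes\xi_r.
$$
The space $\mathcal K^{\otimes r}$ is an orthogonal sum of $2^r$ copies of $\mathcal H^{\otimes r}$. Let $G_i$ map the product of the first summands to the product of the second summands by the tensor $T_i$, with its first $r$ indices as inputs, and let $G_i$ vanish on the other copies. The symmetric operator $B_i=2^{r-1}(G_i+G_i^{\mathsf T})$ satisfies $\langle\xi,B_i\xi\rangle=y_i(x)$.

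For $S\subset[r]$, let $\beta_S$ be the contraction of $B_i\xi$ with $\xi_k$ for all $k\notin S$. Then $|\beta_\emptyset|\leq1$. If $S$ is nonempty, $\beta_S$ is $2^{|S|/2-1}$ times the orthogonal sum of $T_i^S$ and $T_i^{r+S}$, where $r+S=\{r+k:k\in S\}$. Lemma~\ref{lem:contraction} and the choice of $s$ give
\begin{equation}\label{eq:beta}
s^{-|S|}\|\beta_S\|^2
\leq\Delta\left(\frac{2R}{s}\right)^{|S|}m^{|S|-1}
\leq\Delta m^{|S|/r-1}\leq\Delta.
\end{equation}

Now let $\psi_x=\xi_1^{\otimes s}\otimes\cdots\otimes\xi_r^{\otimes s}$. For $j\in[s]^r$, let $B_i^{(j)}$ act as $B_i$ on the $j_k$th copy of $\mathcal K$ in each group $k$, and as the identity on the other factors. Let $H_i$ be the average of these $s^r$ operators, so that $\langle\psi_x,H_i\psi_x\rangle=y_i(x)$. If $j$ and $j'$ agree exactly on $S$, then
$$
\langle B_i^{(j)}\psi_x,B_i^{(j')}\psi_x\rangle=\|\beta_S\|^2.
$$
The proportion of such pairs is at most $s^{-|S|}$. Summing over $S$ and using \eqref{eq:beta} completes the proof.
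\end{proof}

\section{Entropic descent and the cost of an update}\label{sec:descent}

Our predictor is a positive definite matrix $P$ of trace one. For a unit vector $\psi$, the relative entropy of the projection onto $\psi$ with respect to $P$ is
$$
D(\psi\|P)=-\langle\psi,(\ln P)\psi\rangle.
$$
It is nonnegative because the eigenvalues of $P$ are at most one. We shall use the Golden--Thompson inequality \cite[Section IX.3]{Bhatia}, which states that $\tr e^{A+B}\leq\tr(e^Ae^B)$ for real symmetric matrices $A$ and $B$.

\begin{lemma}\label{lem:descent}
Let $H_1,\ldots,H_n$ be real symmetric matrices of order $N$. Suppose that every $x\in\{-1,1\}^n$ is assigned a unit vector $\psi_x$ with $\|H_i\psi_x\|^2\leq V$ for all $i$. Then, for uniformly random $x$,
$$
\E\sum_{i=1}^nx_i\langle\psi_x,H_i\psi_x\rangle\leq\sqrt{2nV\ln N}.
$$
\end{lemma}

\begin{proof}
Fix $\lambda>0$. Starting from $P_0=I/N$, we read the bits in order and set
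$$
h_i=\lambda x_iH_i-\frac{\lambda^2}{2}H_i^2,
\qquad
P_i=\frac{\exp(\ln P_{i-1}+h_i)}{Z_i},
$$
where $Z_i$ normalizes the trace. Since $\ln P_i=\ln P_{i-1}+h_i-(\ln Z_i)I$,
\begin{equation}\label{eq:drop}
D(\psi_x\|P_{i-1})-D(\psi_x\|P_i)
=\lambda x_i\langle\psi_x,H_i\psi_x\rangle
-\frac{\lambda^2}{2}\|H_i\psi_x\|^2-\ln Z_i.
\end{equation}

The Golden--Thompson inequality gives $Z_i\leq\tr(P_{i-1}e^{h_i})$. The matrix $P_{i-1}$ is independent of $x_i$, and
$$
\E e^{h_i}=\cosh(\lambda H_i)\,e^{-\lambda^2H_i^2/2}\preceq I,
$$
because $\cosh z\leq e^{z^2/2}$ for real $z$. Hence $\E\ln Z_i\leq\ln\E Z_i\leq0$.

The potential starts at $\ln N$ and remains nonnegative. Summing \eqref{eq:drop} and taking expectations, we obtain
$$
\lambda\,\E\sum_{i=1}^nx_i\langle\psi_x,H_i\psi_x\rangle
\leq\ln N+\frac{\lambda^2nV}{2}.
$$
It remains to optimize $\lambda$.
\end{proof}

The quadratic term in \eqref{eq:drop} is evaluated at $\psi_x$. Large eigenvalues of $H_i$ therefore do no harm if $\psi_x$ has little weight on their eigenvectors.

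\begin{proposition}\label{prop:answers}
A $\Delta$-smooth scheme of length $m$ and advantage $\gamma$ satisfies
\begin{equation}\label{eq:answers-many}
\gamma^2n\leq C_q\Delta R\,m^{1-1/r}\ln(2mR),
\end{equation}
where $r=\lceil q/2\rceil$. If $q=2$, then
\begin{equation}\label{eq:answers-two}
\gamma^2n\leq2\Delta R\ln(2mR).
\end{equation}
\end{proposition}

\begin{proof}
For either representation of Section~\ref{sec:representation}, Lemma~\ref{lem:descent} and \eqref{eq:advantage} give $\gamma^2n\leq2V\ln N$. We insert the values of $V$ and $N$ from Lemmas~\ref{lem:many} and~\ref{lem:two}.
\end{proof}

\section{Estimating the outputs from sampled answers}\label{sec:sampling}

We turn to the queries. The estimates of this section are those of \cite{Mann,KT}, arranged so that the two lemmas can be used again in Section~\ref{sec:histories}.

For a finite set $\mathcal Z\subset\mathbb R^n$ and uniformly random $x$,
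\begin{equation}\label{eq:finite}
\E\max_{z\in\mathcal Z}\langle x,z\rangle
\leq\sqrt{2\ln|\mathcal Z|}\,\max_{z\in\mathcal Z}\|z\|.
\end{equation}
Indeed, $\E e^{\lambda\langle x,z\rangle}\leq e^{\lambda^2\|z\|^2/2}$, and one sums over $z$, applies Jensen's inequality, and optimizes $\lambda$.

\begin{lemma}\label{lem:description}
Let $\omega$ be a random variable independent of $x$. Suppose that $\widehat y(x,\omega)\in[-1,1]^n$ takes at most $N$ values for each fixed $\omega$. If the scheme has advantage $\gamma$, then
$$
\gamma\leq\sqrt{\frac{2\ln N}{n}}+\frac1n\sum_{i=1}^n\E|\widehat y_i-y_i|.
$$
\end{lemma}

\begin{proof}
Replace $y$ by $\widehat y$ in \eqref{eq:advantage}, and apply \eqref{eq:finite} conditionally on $\omega$.
\end{proof}

\begin{lemma}\label{lem:variance}
Let $F$ be a real function on a product of $q$ finite probability spaces, and let $F_S$ be its conditional expectation given the coordinates in $S$. Draw $s$ points from each space, all independently, and let $\overline F$ be the average of $F$ over the resulting $s^q$ tuples. Then $\E\overline F=\E F$ and
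$$
\Var\overline F\leq\sum_{\emptyset\neq S\subset[q]}s^{-|S|}\,\E F_S^2.
$$
\end{lemma}

\begin{proof}
Two terms of the average whose sample indices agree exactly on $S$ have covariance $\Var F_S$, which is zero when $S$ is empty. The proportion of such pairs is at most $s^{-|S|}$.
\end{proof}

We always truncate an estimate of $y_i$ to $[-1,1]$, which cannot increase its error. In a private scheme we discard the queries of probability zero.

\begin{proposition}\label{prop:queries}
A $\Delta$-smooth scheme of length $m$ and advantage $\gamma$ satisfies
\begin{equation}\label{eq:queries-many}
n\leq C_q\Delta\gamma^{-4}\ell\,m^{1-1/q}.
\end{equation}
A private two-server scheme with advantage $\gamma$ satisfies, for $k=1,2$,
\begin{equation}\label{eq:queries-two}
2^{t_k}\geq c_\gamma\left(\frac n\ell\right)^2.
\end{equation}
\end{proposition}

\begin{proof}
Fix $x$ and $i$, and evaluate $g_i$ at the true answers. In the smooth case take $F=m^q\pi_ig_i$ on $[m]^q$ with the uniform measure. Then $\E F=y_i(x)$, and \eqref{eq:collision} gives $\E F_S^2\leq\Delta m^{|S|-1}$ for nonempty $S$. With $s=\lceil2^{q+2}\Delta\gamma^{-2}m^{1-1/q}\rceil$, Lemma~\ref{lem:variance} gives $\Var\overline F\leq\gamma^2/4$.

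We use the same samples for every $i$. Once they are fixed, all $n$ estimates are determined by $qs$ answers, so there are at most $2^{qs\ell}$ vectors of estimates. Lemma~\ref{lem:description} gives
\begin{equation}\label{eq:sample-size}
\gamma^2n\leq8qs\ell,
\end{equation}
which proves \eqref{eq:queries-many}.

In the private case take $F(u,v)=\pi_i(u,v)g_i/(\mu_1(u)\mu_2(v))$ with the measure $\mu_1\otimes\mu_2$. Both $F_{\{1\}}$ and $F_{\{2\}}$ are bounded by one. Since $\pi_i(u,v)\leq\mu_2(v)$,
$$
\E F^2\leq\sum_{u,v}\frac{\pi_i(u,v)}{\mu_1(u)}\leq2^{t_1},
$$
and likewise $\E F^2\leq2^{t_2}$. Thus $s=\lceil16\gamma^{-2}2^{t_k/2}\rceil$ gives variance at most $\gamma^2/4$, and \eqref{eq:sample-size} proves \eqref{eq:queries-two}.
\end{proof}

\section{Correction histories and unequal answers}\label{sec:histories}

Proposition~\ref{prop:answers} forces only the longer answer to be long. We now show that shortening the other answer has a price. The idea is to predict the answers of the first server from those of the second, recording only the positions and signs of the corrections. We deliberately take many small steps, because a predictor spread over many corrections can be evaluated from fewer sampled answers.

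\begin{proposition}\label{prop:unequal}
Every private two-server scheme with advantage $\gamma$ satisfies
$$
2^{t_1+2\ell_1}\geq c_\gamma\left(\frac n\ell\right)^3.
$$
\end{proposition}

We first fix the parameters. Put $M=2^{t_1}$, $K=2^{\ell_1}$, and $\eta=\gamma/8$. Choose $0<\theta\leq\eta$, depending only on $\gamma$, so that $\theta\ln(2e/\theta)\leq\eta^2/4$, and let
\begin{equation}\label{eq:parameters}
L=\frac{4\ell}{\eta^2},
\qquad
s=\left\lfloor\frac{\eta^2n}{8\ell}\right\rfloor,
\qquad
\lambda=\frac{K}{\eta\theta n}.
\end{equation}
We may assume that $n/\ell$ is larger than a suitable constant depending on $\gamma$, so that $s\geq c_\gamma n/\ell$. If $K^2>\eta^4s$, the proposition follows from \eqref{eq:queries-two}. For the rest of this section we therefore assume that
\begin{equation}\label{eq:small-K}
K^2\leq\eta^4s.
\end{equation}
Then $K\leq\sqrt n$, and hence $\lambda\leq\eta$ because $n$ is large.

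\subsection{Removing pairs which serve many indices}

We write $u$ and $v$ for the two queries, and $\pi_i(u|v)=\pi_i(u,v)/\mu_2(v)$. Call the pair $(u,v)$ \emph{heavy} if
$$
W(u,v)=\sum_{i=1}^n\pi_i(u|v)>L.
$$

\begin{lemma}\label{lem:heavy}
If every $g_i$ is replaced by zero on the heavy pairs, the resulting scheme has advantage $7\eta$.
\end{lemma}

\begin{proof}
A fixed pair $(u,v)$ has at most $2^{2\ell}$ possible pairs of answers $a$, and $\sum_i\pi_i(u|v)^2\leq W(u,v)$. If the pair is heavy, \eqref{eq:finite} gives
$$
\E\max_a\sum_{i=1}^nx_i\pi_i(u|v)g_i(u,v,a)
\leq\sqrt{4\ell W(u,v)}\leq\eta W(u,v).
$$
Multiply by $\mu_2(v)/n$ and sum over the heavy pairs. Since $\sum_uW(u,v)=n$, their contribution to \eqref{eq:advantage} is at most $\eta$.
\end{proof}

From now on, $g_i$ and $y_i$ refer to this modified scheme.

\subsection{The update rule and the number of corrections}

Fix $x$. We work with real functions of $(u,\alpha)\in U_1\times\{-1,1\}^{\ell_1}$, and take inner products with respect to the product of $\mu_1$ and the uniform probability measure. Define
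\begin{align*}
\Psi(u,\alpha)&=K\,1_{\{\alpha=a_1(u,x)\}},\\
\phi_{i,v}(u,\alpha)&=\frac{\pi_i(u|v)}{\mu_1(u)}\,
g_i\bigl(u,v,\alpha,a_2(v,x)\bigr),\\
\Phi_i&=\sum_v\mu_2(v)\phi_{i,v}.
\end{align*}
Since $\sum_v\mu_2(v)\pi_i(u|v)=\mu_1(u)$, the function $\Phi_i$ is bounded by one. Thus
$$
\|\Psi\|^2=K,
\qquad
\|\Phi_i\|\leq1,
\qquad
\langle\Psi,\Phi_i\rangle=y_i(x).
$$
Notice that $\phi_{i,v}$ depends on $x$ only through the answer $a_2(v,x)$.

Start with $w=0$ and process $i=1,\ldots,n$ in order. At step $i$, the prediction is $z_i=\langle w,\Phi_i\rangle$. If $|z_i-y_i|\leq\eta$, leave $w$ unchanged. Otherwise record $i$ and the sign $\sigma_i$ of $y_i-z_i$, and replace $w$ by $w+\lambda\sigma_i\Phi_i$. The \emph{history} consists of the set $J$ of recorded indices and their signs.

\begin{lemma}\label{lem:history}
For every $x$ we have $|J|\leq\theta n$. At most $e^{\eta^2n/4}$ histories occur as $x$ varies.
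\end{lemma}

\begin{proof}
A correction decreases $\|\Psi-w\|^2$ by
$$
2\lambda|y_i-z_i|-\lambda^2\|\Phi_i\|^2
\geq2\lambda\eta-\lambda^2\geq\lambda\eta.
$$
The initial value is $K$, so $|J|\leq K/(\lambda\eta)=\theta n$. The number of signed subsets of $[n]$ with at most $\theta n$ elements is at most $(2e/\theta)^{\theta n}$, and the choice of $\theta$ gives the second assertion.
\end{proof}

\subsection{Evaluating the predictor from a sample}

Draw $v_1,\ldots,v_s,v_1',\ldots,v_s'$ independently from $\mu_2$, and independently of $x$. The history does not depend on these samples. Put
$$
F_i(v,v')=\lambda\sum_{j\in J,\ j<i}\sigma_j\langle\phi_{i,v},\phi_{j,v'}\rangle,
\qquad
\widehat z_i=\frac1{s^2}\sum_{p,p'=1}^sF_i(v_p,v'_{p'}).
$$

\begin{lemma}\label{lem:replay}
For fixed $x$ and $i$, the estimate $\widehat z_i$ has mean $z_i$ and variance at most
$$
V_0=2\eta^2+\frac{K^2ML}{\eta^2\theta ns^2}.
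$$
\end{lemma}

\begin{proof}
Before step $i$ we have $w=\lambda\sum_{j\in J,\,j<i}\sigma_j\Phi_j$, which gives the mean. Let $d=|J|$. Define $W_J(u,v')=\sum_{j\in J}\pi_j(u|v')$ if $(u,v')$ is not heavy, and $W_J(u,v')=0$ otherwise. Then
\begin{equation}\label{eq:WJ}
W_J\leq L,
\qquad
\E_{v'}W_J(u,v')\leq d\mu_1(u),
\qquad
\sum_uW_J(u,v')\leq d.
\end{equation}
Since every $g_j$ vanishes on the heavy pairs,
\begin{equation}\label{eq:kernel}
|F_i(v,v')|\leq\lambda\sum_u\pi_i(u|v)\frac{W_J(u,v')}{\mu_1(u)}.
\end{equation}
Using \eqref{eq:WJ} and $\E_v\pi_i(u|v)=\mu_1(u)$, we see that both $|\E_vF_i|$ and $|\E_{v'}F_i|$ are at most $\lambda d$. Jensen's inequality for the probability measure $\pi_i(\cdot|v)$ in \eqref{eq:kernel} also gives
$$
\E F_i^2\leq\lambda^2\sum_u\frac{\E_{v'}W_J(u,v')^2}{\mu_1(u)}
\leq\lambda^2MLd.
$$
By Lemma~\ref{lem:variance},
$$
\Var\widehat z_i\leq\frac{2\lambda^2d^2}{s}+\frac{\lambda^2MLd}{s^2}.
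$$
We finish by inserting $d\leq\theta n$, \eqref{eq:parameters}, and \eqref{eq:small-K}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unequal}]
Let $\widehat y_i$ be the truncation of $\widehat z_i$ to $[-1,1]$. For fixed samples, the vector $\widehat y$ is determined by the history and by $2s$ answers of the second server. It therefore takes at most
$$
e^{\eta^2n/4}\,2^{2s\ell}\leq e^{\eta^2n/2}
$$
values. For fixed $x$, the expected error $\E|\widehat y_i-y_i|$ is at most $\eta+\sqrt{V_0}$ when $i\notin J$, and at most $2$ when $i\in J$. Lemmas~\ref{lem:description}, \ref{lem:heavy}, and~\ref{lem:history} give
$$
7\eta\leq\eta+\bigl(\eta+\sqrt{V_0}+2\theta\bigr).
$$
Since $\theta\leq\eta$, it follows that $V_0\geq9\eta^2$. Hence
$$
K^2M\geq\frac{7\eta^4\theta ns^2}{L}\geq c_\gamma\left(\frac n\ell\right)^3,
$$
as required.
\end{proof}

\section{Combining the estimates and proving the main theorems}\label{sec:proofs}

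\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
By Lemma~\ref{lem:smooth}, we may apply \eqref{eq:answers-two} with $\Delta=2$ and $m=2^{t+1}$. This gives
$$
\gamma^2n\leq(4\ln2)R\,(t+\log R+2),
$$
and $4\ln2<3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:communication}]
We may assume that $t,\ell\leq6\log n$, since otherwise all three assertions hold. Take $R=2^\ell$, and write $E$ for a quantity bounded by $C_{q,\gamma}\log\log n$, which may change from line to line. Lemma~\ref{lem:smooth}, \eqref{eq:answers-many}, and \eqref{eq:queries-many} give
\begin{equation}\label{eq:two-bounds}
\ell+\left(1-\frac1r\right)t\geq\log n-E
\quad\text{and}\quad
t\geq\frac{q}{q-1}\log n-E.
\end{equation}
Adding $1/r$ times the second inequality to the first and multiplying by $q$, we obtain \eqref{eq:many}. The case $q=2$ is \eqref{eq:six}.

For \eqref{eq:unequal}, number the servers so that $\ell_2=\ell$. The first inequality in \eqref{eq:two-bounds} gives $\ell_2\geq\log n-E$. By \eqref{eq:queries-two}, both $t_1$ and $t_2$ are at least $2\log n-E$. Finally, Proposition~\ref{prop:unequal} gives $t_1+2\ell_1\geq3\log n-E$. Therefore
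$$
t_2+\ell_2\geq3\log n-E
\quad\text{and}\quad
t_1+\ell_1=\frac{t_1+(t_1+2\ell_1)}{2}\geq\frac52\log n-E.
$$
The sum of these inequalities is \eqref{eq:unequal}.
\end{proof}

\section{Locally decodable codes over large alphabets}\label{sec:codes}

Let $\Sigma=\{-1,1\}^\ell$ and $0<\delta\leq1$. A code $\mathcal C:\{-1,1\}^n\to\Sigma^m$ is \emph{$(q,\delta,\varepsilon)$-locally decodable} if a randomized decoder, given $i$, reads $q$ symbols of a word nonadaptively and returns $x_i$ with probability at least $\frac12+\varepsilon$ whenever the word differs from $\mathcal C(x)$ in at most $\delta m$ positions. If the decoder inspects at most $b$ bits of each symbol, define $R$ by \eqref{eq:R}. In every case $R\leq|\Sigma|$.

\begin{corollary}\label{cor:codes}
Every $(2,\delta,\varepsilon)$-locally decodable code satisfies
\begin{equation}\label{eq:code-two}
m\geq\frac1{2R}\exp\left(\frac{2\delta\varepsilon^2n}{3R}\right).
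\end{equation}
Every $(q,\delta,\varepsilon)$-locally decodable code satisfies
\begin{equation}\label{eq:code-many}
\delta\varepsilon^2n\leq C_qR\,m^{1-1/\lceil q/2\rceil}\ln(2mR).
\end{equation}
\end{corollary}

\begin{proof}
We use the reduction of \cite{KT}. For each $i$, at most $\delta m$ positions are read with probability greater than $q/(\delta m)$. When the decoder asks for one of them, give it a fixed symbol, and instead read and ignore a uniformly random position. On the uncorrupted codeword this simulates the original decoder on a word with at most $\delta m$ corruptions.

Each query now equals any given position with probability at most $(q/\delta+1)/m$. Giving the codeword to each of $q$ servers, we obtain a $\frac{q+1}{\delta}$-smooth scheme of length $m$ and advantage $2\varepsilon$. Both assertions follow from Proposition~\ref{prop:answers}.
\end{proof}

For fixed $\delta$ and $\varepsilon$, the bound of \cite{WdW} has $n/|\Sigma|^2$ in the exponent and gives no information once $|\Sigma|$ reaches $\sqrt n$. Estimate \eqref{eq:code-two} remains superpolynomial as long as $|\Sigma|=o(n/\log n)$.

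In \eqref{eq:code-many} the point is the linear dependence on $R$. For odd $q$ and bounded alphabets, better exponents of $m$ are known \cite{AGKM,BHKL,JM}, and we do not improve those results.

\section{Further remarks}

The constant $6$ has two sources. Sampling gives $t\geq(2-o(1))\log n$, as in the earlier work, and descent gives $\ell\geq(1-o(1))\log n$. None of our inequalities excludes a scheme with $t=(2+o(1))\log n$ and $\ell=(1+o(1))\log n$, so a larger constant needs an additional argument.

For unequal messages we reach $\frac{11}{2}$ and not $6$. The proof does give $(6-o(1))\log n$ if the shorter answer has $o(\log n)$ bits or at least $(1-o(1))\log n$ bits. The loss is greatest when it has about $\frac12\log n$ bits. Replacing $2\ell_1$ by $\ell_1$ in Proposition~\ref{prop:unequal} would remove this loss, and we do not know whether that stronger estimate holds.

Finally, all our results concern one round of communication. With interaction the later queries may depend on the database, and the tensors of Section~\ref{sec:representation} would have to be constructed differently.

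\end{document}
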